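# The finiteness properties of the Bieri–Strebel groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for a Bieri–Strebel group $G(I;A,P)$ of a compact interval to be finitely generated, finitely presented, of type $\mathrm{FP}_n$ or of type $\mathrm F_n$. For example, the analogue of Thompson's group with slopes $(3/2)^k$ is finitely generated but not finitely presented, and the analogue with slopes $(\sqrt2)^k$ is of type $\mathrm{FP}_\infty$ but not finitely presented. We also compute the BNSR-invariants of all these groups, proving a conjecture of Spahn and Zaremsky.

## 1. Introduction

Let $P\ne1$ be a subgroup of $\mathbb R_{>0}$, let $A\neq0$ be a $P$-invariant subgroup of $\mathbb R$, and let $I=[\alpha,\beta]$ with $\alpha<\beta$ in $A$. The *Bieri–Strebel group* $G=G(I;A,P)$ consists of the increasing piecewise linear homeomorphisms of $I$ with slopes in $P$ and finitely many breakpoints, all in $A$. Thompson's group $F$ is $G([0,1];\mathbb Z[\frac12],\langle2\rangle)$.

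Let $\Gamma=A\rtimes P$ be the group of maps $u\mapsto pu+a$, and write $\gamma'$ for the slope of $\gamma\in\Gamma$. Put
$$A_0=\sum_{p\in P}(p-1)A,\qquad Q=A/A_0,\qquad \Gamma_0=A_0\rtimes P,\qquad \Lambda=\mathbb Z[\{\gamma\in\Gamma:\gamma'\le1\}].$$

### Previous results

In their 1985 memoir [BS], Bieri and Strebel characterized finite generation for the analogous groups of the line and the half-line. For compact $I$ they showed that if $G$ is finitely generated, then $\Gamma$ is finitely generated and $Q$ is finite. They left the converse open. A characterization of finite generation is still recorded as open in 2026 [AG, §4].

Positive results were confined to special families:

- Type $\mathrm F_\infty$ was proved for $F$ by Brown and Geoghegan [BrG].
- It was proved by Brown and Stein when $P$ is generated by finitely many integers and $A=\mathbb Z[P]$ [St].
- Certain quadratic slopes were treated by Cleary [Cl], Burillo–Nucinkis–Reeves and Winstone; see [Mo]. These methods use regular subdivisions or tree pairs, which need not exist [Mo].

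Tanner [Ta] proved finite generation results for the discontinuous ($V$-type) analogues. The preface of [BS] observes that every $G$ shown to be finitely generated seemed also to be finitely presented and of type $\mathrm{FP}_\infty$.

The higher BNSR-invariants were known for $F$ [BGK], the groups $F_n$ (Kochloukova, Zaremsky [Z]), the Stein groups $F_{2,n}$ [SZ] and the golden mean group [MNS]. Spahn and Zaremsky [SZ, §4.1] conjectured the answer for all Brown–Stein–Thompson groups. They raised the problem of when $G$ is finitely presented or of type $\mathrm F_\infty$, and asked whether $\Sigma^2(G)=\Sigma^\infty(G)$ in the latter case.

### New results

**Theorem A.** *Let $n\ge1$. The group $G$ is of type $\mathrm{FP}_n$ if and only if all of the following hold:*

1. *$Q$ is finite;*
2. *$\Gamma$ is of type $\mathrm{FP}_n$;*
3. *$H_{n+1}(\Gamma_0;\mathbb Z)$ is finitely generated;*
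4. *the trivial left $\Lambda$-module $\mathbb Z$ is of type $\mathrm{FP}_{n-1}$, that is, $[\gamma\mapsto-\log\gamma']\in\Sigma^{n-1}(\Gamma;\mathbb Z)$.*

*In particular, $G$ is finitely generated if and only if $Q$ is finite and both $\Gamma$ and $H_2(\Gamma_0;\mathbb Z)$ are finitely generated.*

A *semimodule* is a subset of $A_{>0}$ closed under addition and under multiplication by $P$.

**Theorem B.** *The group $G$ is finitely presented if and only if it is of type $\mathrm{FP}_2$ and $A_{>0}$ is a finitely generated semimodule.*

For $n\ge2$, type $\mathrm F_n$ means finitely presented and of type $\mathrm{FP}_n$. So these theorems reduce all the properties $\mathrm F_n$ and $\mathrm{FP}_n$ to the metabelian group $\Gamma$ and the order on $A$. When $A$ has finite rank, conditions (2) and (4) are decided by theorems of Åberg [Å] and Meinert [Me].

**Theorem C.** *Put $\chi_\alpha(g)=\log g'(\alpha)$ and $\chi_\beta(g)=\log g'(\beta)$. If $G$ is of type $\mathrm F_n$ with $n\ge2$, then the complement of $\Sigma^n(G)$ in the character sphere is*
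$$\{[a\chi_\alpha+b\chi_\beta]: a,b\ge0,\ a+b>0\}.$$

This proves the conjecture of [SZ] and answers their question about $\Sigma^\infty$ affirmatively.

**Corollary D.** *For real $\lambda>1$ let $G(\lambda)=G([0,1];\mathbb Z[\lambda^{\pm1}],\langle\lambda\rangle)$.*

- *(a) $G(\lambda)$ is finitely generated if and only if $\lambda$ is an algebraic integer, or is algebraic and not Galois conjugate to $\lambda^{-1}$.*
- *(b) $G(\lambda)$ is of type $\mathrm{FP}_2$ if and only if $\lambda$ is an algebraic integer. It is then of type $\mathrm{FP}_\infty$.*
- *(c) $G(\lambda)$ is finitely presented if and only if $\lambda$ is a Perron number, that is, an algebraic integer whose other conjugates have modulus less than $\lambda$. It is then of type $\mathrm F_\infty$.*

The larger root of $2t^2-7t+2$ shows that the necessary conditions of Bieri and Strebel are not sufficient.

**Corollary E.** *For irrational $\theta\in(0,1)$, the group $G([0,1];\mathbb Z[\frac12]+\theta\mathbb Z[\frac12],\langle2\rangle)$ is of type $\mathrm{FP}_\infty$ and is not finitely presented. These groups have no non-abelian free subgroups, and they fall into $2^{\aleph_0}$ isomorphism classes.*

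Groups of type $\mathrm{FP}_\infty$ that are not finitely presented were first found by Bestvina and Brady [BB], and uncountably many were found by Leary [Le]. I know of no earlier example without non-abelian free subgroups.

**Corollary F.** *Let $q_0,\dots,q_n$ be distinct primes, with $n\geq1$. If $A=\mathbb Z[1/(q_0\cdots q_n)]$ and $P=\langle q_1/q_0,\dots,q_n/q_0\rangle$, then $G$ is of type $\mathrm{FP}_n$ but not of type $\mathrm{FP}_{n+1}$.*

The proofs use no tree pairs. We compare $G$ with $\Gamma$ through a category of embeddings of intervals. This is inspired by the comparison, due to Mather, Segal and Greenberg, between the homology of a group of homeomorphisms and that of its groupoid of germs; see [GS].

## 2. Preliminaries

### PL maps

An *interval* is a set $[a,b]$ with $a<b$ in $A$, and $J^\circ$ denotes the interior of $J$. A *half-line* is closed and has its endpoint in $A$. A *PL map* is a continuous map given by elements of $\Gamma$ on finitely many pieces, with breakpoints in $A$. Its *class* is $f(a)-a\in Q$, which does not depend on $a\in A$.

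Write $G_J=G(J;A,P)$. Extending by the identity gives $G_J\le G_I$ for $J\subset I$. Let $G^c$ be the subgroup of elements of $G$ that are the identity near $\alpha$ and $\beta$.

The subgroup $A_0$ is dense in $\mathbb R$. Two intervals are PL homeomorphic if and only if their lengths agree in $Q$ [BS, Theorem A4.1]. We use two consequences freely:

- Two increasing tuples in $A\cap I^\circ$ lie in the same $G$-orbit if and only if they agree termwise in $Q$.
- A PL map of class $0$ between intervals in $I^\circ$ extends to an element of $G^c$.

For $p>1$ in $P$, a *bump* has slope $p$ on $[a,a+\delta]$, has slope $p^{-1}$ on $[a+\delta,a+\delta+p\delta]$, and is the identity elsewhere. Bumps show that the endpoint slopes give $G/G^c\cong P\times P$. Multiplying finitely many bumps, we obtain a *push* of $I$: an element $x$ with $x(u)>u$ on $I^\circ$ and with endpoint slopes $p$ and $p^{-1}$.

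Suppose $G$ is finitely generated. Then $P$ is finitely generated. Every point of $A\cap I^\circ$ is a breakpoint of some element, so it lies in the orbit of a breakpoint of a generator. Hence $Q$ is finite and $A$ is countable. Conditions (1) and (2) have the same consequences. **In Sections 2–7 we may therefore assume that $P$ is finitely generated, $Q$ is finite and $A$ is countable.**

**Lemma 2.1.** *If $J\subset I$, then $G_I$ is obtained from $G_J$ by finitely many ascending HNN extensions.*

*Proof.* By symmetry it suffices to treat $J=[\alpha,a]$ with $a<\beta$. Let $p<1$ be a primitive element of the free abelian group $P$, and let $x$ be a push of $I$ with $x'(\beta)=p$. Then $x^{-1}G_Jx\le G_J$, and $\bigcup_k x^kG_Jx^{-k}$ is the kernel of $g\mapsto g'(\beta)$. So $\langle G_J,x\rangle$ is an ascending HNN extension of $G_J$. It is normal in $G_I$ with free abelian quotient of finite rank, so the remaining steps are semidirect products with $\mathbb Z$. ∎

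Any interval embeds affinely in any other. So all the groups $G_J$ have the same finiteness properties.

### Defects

We use the direct product criterion of Bieri and Eckmann [BE] in the following form. Let $R$ be a ring or a small category. For a category, left and right modules are covariant and contravariant functors to abelian groups, and free modules are direct sums of representable ones.

Let $W$ be a right module and $M$ a left module with a free (or flat) resolution $F$. Define $D_k(W;M)$ to be the $k$th homology of the mapping cone of
$$W^{\mathbb N}\otimes_RF\longrightarrow(W\otimes_RF)^{\mathbb N}.$$
These groups vanish for $k<0$ and have long exact sequences in both variables. In particular, if $D_{k-1}(-;M)$ vanishes identically, then $D_k(-;M)$ is right exact.

For a group $H$, write $D_k^H(N)$ for $D_k(N;\mathbb Z)$ over $\mathbb ZH$. Like homology, this is functorial in $(H,N)$, and $H$ acts trivially on it.

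**(D1)** If $F$ is free and finitely generated in degrees $\le m$, then the displayed map is an isomorphism in those degrees. So $D_k=0$ for $k\le m$.

**(D2)** Let $R$ be a countable ring and $M$ a countable module. If $D_k(R;M)=0$ for $k\le m$, then $M$ is of type $\mathrm{FP}_m$. Indeed, $D_0=0$ says that every sequence in $M$ lies in a finitely generated submodule. Apply this to an enumeration of $M$, and then shift dimensions.

**(D3)** Let $H$ be countable with $H_{k-1}(H;\mathbb Z)$ finitely generated. Then $D^H_k(\mathbb Z)=0$ if and only if $H_k(H;\mathbb Z)$ is finitely generated. This follows in the same way, since $H_*(H;\mathbb Z^{\mathbb N})=\mathbb Z^{\mathbb N}\otimes H_*(H;\mathbb Z)$.

## 3. From $G$ to the affine category

Let $\mathcal E$ be the category whose objects are the intervals and whose morphisms are the PL maps, not necessarily surjective. Let $\mathcal A$ be the subcategory of affine maps, so that
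$$\mathcal A(J,K)=\{\gamma\in\Gamma:\gamma J\subset K\}.$$
A *presheaf* is a right $\mathcal A$-module. It is *PL* if it extends to a right $\mathcal E$-module. For a presheaf $X$, put $d_k(X)=D_k(X;\mathbb Z)$, where $\mathbb Z$ is the constant left $\mathcal A$-module.

Let $\Omega(J)=\ker(\mathbb Z[A\cap J]\to\mathbb Z)$. Let $C_k(J)$ be the free abelian group on the tuples $a_0<\dots<a_{k+1}$ in $A\cap J$. With the simplicial boundary, $C_*$ is a resolution of the left $\mathcal E$-module $\Omega$.

**Lemma 3.1.** *For every right $\mathcal E$-module $W$, the group $D_k(W;\Omega)$ computed over $\mathcal E$ is isomorphic to $d_{k+1}(W)$.*

*Proof.* We first show that $D_k(W;\Omega)$ is the same over $\mathcal E$ and over $\mathcal A$. Since $\Gamma$ acts freely on pairs of distinct points, $C_*$ is free over $\mathcal A$. So it suffices to show that $\widetilde C=\mathbb Z\mathcal E\otimes_{\mathcal A}C$ also resolves $\Omega$.

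A basis element of $\widetilde C_k(J)$ is a tuple $b_0<\dots<b_{k+1}$ together with a PL map $f:[b_0,b_{k+1}]\to J$, modulo $\Gamma$. Equivalently, it is the tuple $a_i=f(b_i)$ together with the finitely supported function $s:A\cap(a_0,a_{k+1})\to P$ that records the jumps in slope of $f^{-1}$. The face maps restrict $s$.

Filter $\widetilde C(J)$ by the number of jumps. The part without jumps is $C(J)$. The other graded pieces split as sums over the functions $s\ne1$. If the first and last jumps of $s$ are at $u\le v$, its summand is spanned by the tuples with $a_0<u$ and $a_{k+1}>v$. Up to a shift, this is the chain complex of the simplex on $A\cap J$, relative to the union of the faces spanned by the points $\ge u$ and by the points $\le v$. These two faces meet, so the summand is acyclic. Hence the natural map $\widetilde C\to C$, which forgets $s$, is a quasi-isomorphism.

By (D1), it remains to show that $K\mapsto\mathbb Z[A\cap K]$ is of type $\mathrm{FP}_\infty$ over $\mathcal A$. Fix $p<1$ in $P$ and $a>0$ in $A$. Let $J$ be $[0,a]$, $[-a,0]$ or $[-a,a]$. Multiplication by $p$ is an endomorphism of $J$, and $1-p$ acts injectively on the free module $\mathbb Z\mathcal A(J,-)$.

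At $K=[u,v]$, the cokernel has as a basis the cosets $\gamma\langle p\rangle$ with $\gamma(0)$ in $[u,v)$, $(u,v]$ or $(u,v)$ respectively. The finitely generated abelian group $P/\langle p\rangle$ acts freely on this basis. So the coinvariants are again of type $\mathrm{FP}_\infty$. They are the modules on the left and in the middle of the exact sequence
$$0\to\mathbb Z[A\cap(u,v)]\to\mathbb Z[A\cap[u,v)]\oplus\mathbb Z[A\cap(u,v]]\to\mathbb Z[A\cap K]\to0.\qquad∎$$

Let $\mathrm{Emb}(J)$ be the free abelian group on the PL maps $J\to I^\circ$. This is a right $\mathcal E$-module with a commuting left action of $G$.

**Proposition 3.2.** *Let $n\ge1$.*

*(a) If $G$ is of type $\mathrm{FP}_n$, then $d_k(W)=0$ for all PL presheaves $W$ and all $k\le n+1$.*

*(b) Suppose $G$ is of type $\mathrm{FP}_{n-1}$. Let $N=\mathbb Z$ if $n=1$, and $N=\mathbb ZG$ if $n\ge2$. Put $W=N\otimes_G\mathrm{Emb}$. If $d_{n+1}(W)=0$, then $D_n^G(N)=0$.*

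*Proof.* Over $\mathcal E$, the module $C_k$ is a finite direct sum of modules $\mathbb Z[\mathcal E(J,-)/H]$, one for each element of $Q^{k+1}$. Here $J$ is subdivided into intervals $J_0,\dots,J_k$, and $H=G_{J_0}\times\dots\times G_{J_k}$. Since $H$ acts freely on each set $\mathcal E(J,K)$,
$$D_*(W;\mathbb Z[\mathcal E(J,-)/H])=D_*^H(W(J)).$$
So if $G$ is of type $\mathrm{FP}_m$, then $D_j(W;C_k)=0$ for all $j\le m$ and all $k$. Dimension shifting and Lemma 3.1 give (a). In case (b) they give an exact sequence
$$D_n(W;C_1)\xrightarrow{\ \partial\ }D_n(W;C_0)\to d_{n+1}(W)\to0.$$
It suffices to construct a surjection $\operatorname{tr}:D_n(W;C_0)\to D_n^G(N)$ with $\operatorname{tr}\circ\,\partial=0$.

*Construction.* A PL map $f:J\to I^\circ$ gives a homomorphism $G_J\to G$. This makes $N$ a $G_J$-module, which we call $N_f$. We obtain maps
$$c_f:D_n^{G_J}(N_f)\to D_n^G(N),\qquad \pi_f:D_n^{G_J}(N_f)\to D_n^{G_J}(W(J)),$$
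the second induced by $v\mapsto v\otimes f$. For $g\in G$, let $r_g:N_{gf}\to N_f$ be right multiplication by $g$. Then $\pi_{gf}=\pi_f\circ r_{g*}$. Since $G$ acts trivially on $D^G_n(N)$, we also have $c_{gf}=c_f\circ r_{g*}$.

Let $Z_f$ be the stabilizer of $f$ in $G$; it is the product of the groups of the two complementary intervals. The module $W(J)$ is the direct sum of the coinvariants $(N_f)_{Z_f}$, over finitely many orbit representatives $f$. There is an exact sequence of $G_J$-modules
$$N_f^{\,m}\xrightarrow{(r_{z_i}-1)}N_f\to(N_f)_{Z_f}\to0 .$$
For $n\ge2$, take $z_1,\dots,z_m$ to generate $Z_f$. For $n=1$, take $m=0$. The functor $D_n^{G_J}$ is right exact. So the images of the maps $\pi_f$ generate $D_n^{G_J}(W(J))$, and there is a unique homomorphism $\operatorname{tr}$ on this group with $\operatorname{tr}\circ\,\pi_f=c_f$ for all $f$. Uniqueness makes it compatible with PL homeomorphisms between intervals. This defines $\operatorname{tr}$ on $D_n(W;C_0)$.

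*Surjectivity.* Let $H'$ be an ascending HNN extension of a group $H$ of type $\mathrm{FP}_{n-1}$. The Bass–Serre tree gives an exact sequence
$$D_n^H(N)\to D_n^{H'}(N)\to D_{n-1}^H(N)=0.$$
By Lemma 2.1, every $c_f$ is therefore surjective.

*Vanishing on boundaries.* Let $H_0,H_1$ be of type $\mathrm{FP}_{n-1}$. We claim that $D_n^{H_0}\oplus D_n^{H_1}\to D_n^{H_0\times H_1}$ is onto, for any coefficients. Take free resolutions $F^i$ that are finitely generated in degrees $<n$, with $F^i_0=\mathbb ZH_i$. The map
$$(F^0\otimes F^1_0)\oplus(F^0_0\otimes F^1)\to F^0\otimes F^1$$
has free kernel and cokernel, both finitely generated in degrees $\le n$. The claim follows from (D1).

Hence the summand of $D_n(W;C_1)$ belonging to $J=J_0\cup J_1$ is generated by the images of classes $\xi\in D_n^{G_{J_i}}(N_f)$, where $i\in\{0,1\}$ and $f:J\to I^\circ$. Consider the three faces of such an image. The faces $J$ and $J_i$ have opposite signs, and both have trace $c_{f|J_i}(\xi)$. The face $J_{1-i}$ factors through $D_n$ of the trivial group, which is zero. So $\operatorname{tr}\circ\,\partial=0$. ∎

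## 4. Computing $d_*$

Let $\mathcal I$ be the poset of all intervals. It is directed, and $\Gamma$ acts freely on it. For a presheaf $X$, let
$$\mathrm{Ch}_k(X)=\bigoplus_{J_0\subsetneq\dots\subsetneq J_k}X(J_k)$$
be the chain complex of $\mathcal I$ with coefficients in $X$. It consists of induced $\Gamma$-modules. For $\Delta\le\Gamma$, let $h_*(\Delta;X)$ be the homology of its $\Delta$-coinvariants.

The chain complexes of the posets of subintervals of $K$, as $K$ varies, form a free resolution of $\mathbb Z$ over $\mathcal A$. Hence $h_*(\Gamma;X)=\operatorname{Tor}^{\mathcal A}_*(X,\mathbb Z)$. A right $\Gamma$-module $N$ defines a constant presheaf, and since $\mathcal I$ is contractible,
$$d_*(N)=D_*^\Gamma(N).\tag{4.1}$$

Fix an infinite cyclic subgroup $B\le A$. Since $B\trianglelefteq A\trianglelefteq\Gamma$, the Hochschild–Serre spectral sequence gives
$$h_*(B;X)=0\ \Longrightarrow\ h_*(\Gamma;X)=0.\tag{4.2}$$

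For an interval or half-line $K$, let $X_K$ be the sub-presheaf of the constant presheaf $\mathbb Z\Gamma$ given by
$$X_K(J)=\mathbb Z[\{\gamma:\gamma J\subset K\}].$$
If $K$ is an interval, this is the free presheaf $\mathbb Z\mathcal A(-,K)$.

**Proposition 4.1.** *Let $X=\bigoplus_iX_{K_i}\subset N=\bigoplus_i\mathbb Z\Gamma$, over any index set.*

*(a) If all $K_i$ are half-lines, then $d_*(N/X)=0$.*

*(b) If all $K_i$ are intervals, then $d_*(X)\cong D_*(\bigoplus_i\Lambda;\mathbb Z)$, computed over $\Lambda$.*

*Proof.* The complex $\mathrm{Ch}(N/X)$ is the direct sum, over the basis elements $(i,\gamma)$ of $N$, of the relative chain complexes of the pairs
$$\bigl(\mathcal I,\ \{J:J\subset\gamma^{-1}K_i\}\bigr).$$
These are acyclic, so $h_*(\Gamma;N/X)=0$. We need a uniform version of this.

*Claim.* Let $\varepsilon>0$. Let $Y\subset N/X$ be spanned by a $B$-invariant set of basis elements for which $\gamma^{-1}K_i$ has length at least $\varepsilon$. Then $h_*(B;Y^{\mathbb N})=0$.

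Take a discrete $B$-invariant set $Z\subset A$ with gaps at most $\varepsilon/3$, and a number $r\ge\varepsilon$. Let $\mathcal I'$ consist of the intervals of length at most $r$ with endpoints in $Z$. The poset $\mathcal I$ is the directed union of these subposets, so it suffices to prove the claim with $\mathcal I'$ in place of $\mathcal I$.

There are finitely many $B$-orbits of chains in $\mathcal I'$. So the complex for $Y^{\mathbb N}$ is the countable power of the complex for $Y$. The latter is a direct sum of relative complexes as above. It remains to show that $\{J\in\mathcal I':J\subset K\}$ is contractible whenever $K\subset\mathbb R$ is convex of length at least $\varepsilon$.

By taking directed unions, we may assume $K=[z_0,z_m]$, where $z_0<\dots<z_m$ are consecutive points of $Z$. We induct on $m$; for $m=1$ the poset is a point. For $m\ge2$, the elements strictly above the minimal element $[z_{m-1},z_m]$ have a least member, $[z_{m-2},z_m]$. So deleting $[z_{m-1},z_m]$ preserves the homotopy type. After that, $J\mapsto J\cap[z_0,z_{m-1}]$ is a deformation retraction. This proves the claim.

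(a) Apply the claim to $Y=N/X$ and use (4.2). Both $h_*(\Gamma;Y^{\mathbb N})$ and $h_*(\Gamma;Y)$ vanish.

(b) Fix $p>1$ in $P$. Since $X_K\cong X_{\gamma K}$, we may assume that every $K_i$ has length in $[1,p]$. Let $N_c\subset N$ be spanned by the basis elements of slope at most $c$. Put $\Pi=\bigcup_cN_c^{\mathbb N}$, a $\Gamma$-submodule of $N^{\mathbb N}$. Then $X^{\mathbb N}\subset\Pi$, and
$$\Pi/X^{\mathbb N}=\bigcup_c\bigl(N_c/(N_c\cap X)\bigr)^{\mathbb N}.$$
The claim applies to each term, with $\varepsilon=1/c$. By (4.2), $h_*(\Gamma;\Pi/X^{\mathbb N})=0$.

So $d_*(X)$ is the homology of the cone of $\Pi\otimes_\Gamma F\to(N\otimes_\Gamma F)^{\mathbb N}$, where $F$ is a free $\mathbb Z\Gamma$-resolution of $\mathbb Z$. Since $\mathbb Z\Gamma=\bigcup_k\Lambda p^k$, the resolution $F$ is flat over $\Lambda$. For the same reason, $\Pi=N_1^{\mathbb N}\otimes_\Lambda\mathbb Z\Gamma$ and $N=N_1\otimes_\Lambda\mathbb Z\Gamma$. The cone therefore computes $D_*(N_1;\mathbb Z)$ over $\Lambda$, and $N_1=\bigoplus_i\Lambda$. ∎

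## 5. Proof of Theorem A

The $G$-orbits of PL maps $J\to I^\circ$ are classified by their class. So $\mathbb Z\otimes_G\mathrm{Emb}$ is the constant presheaf $\mathbb ZQ=\mathbb Z[\Gamma/\Gamma_0]$, which is therefore PL. By (4.1) and Shapiro's lemma, $d_*(\mathbb ZQ)=D_*^{\Gamma_0}(\mathbb Z)$. Hence (D3) gives:
$$\text{given (2), condition (3) is equivalent to } d_{n+1}(\mathbb ZQ)=0.\tag{5.1}$$

### 5.1 Necessity

Let $G$ be of type $\mathrm{FP}_n$. Condition (1) was proved in Section 2. By Proposition 3.2(a), $d_k$ vanishes for $k\le n+1$ on PL presheaves and on their direct summands.

For $J=[a,b]$, let $V(J)$ be the group of right-continuous step functions $[a,b)\to\mathbb Z\Gamma$ with jumps in $A$. Let $V'(J)$ be the group of finitely supported functions $A\cap J^\circ\to\mathbb Z\Gamma$. Both are right $\mathcal E$-modules under
$$(vf)(u)=v(f(u))\,f_u,$$
where $f_u\in\Gamma$ is the germ of $f$ to the right of $u$. Taking jumps gives an exact sequence of presheaves
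$$0\to\mathbb Z\Gamma\to V\to V'\to0 .$$
So $d_k(\mathbb Z\Gamma)=0$ for $k\le n$. This gives (2), by (4.1) and (D2). Then (5.1) gives (3).

Fix $a<b$ in $A$. Let $V_a$ be the quotient of $\mathbb Z\Gamma$ whose value at $J$ has basis $\{\gamma:a\in\gamma J^\circ\}$. Define $V_b$ in the same way, and define $V_{a,b}$ by requiring both $a$ and $b$ to lie in $\gamma J^\circ$.

Identify $\gamma$ with the function that has value $\gamma$ at $\gamma^{-1}a$ and is zero elsewhere. This makes $V_a$ an $\mathcal E$-submodule of $V'$, and likewise for $V_b$. The presheaf $V_{a,b}$ is the direct summand of the PL presheaf $V_a\otimes V_b$ spanned by the elements $\gamma\otimes\gamma$.

Counting how many of $a,b$ lie in $\gamma J^\circ$ shows that the sequence
$$0\to X_{(-\infty,a]}\oplus X_{[a,b]}\oplus X_{[b,\infty)}\to\mathbb Z\Gamma\to V_a\oplus V_b\to V_{a,b}\to0$$
is exact. Hence $d_k(X_{[a,b]})=0$ for $k\le n-1$. Proposition 4.1(b) and (D2) give (4).

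### 5.2 Sufficiency for $n=1$

By (5.1), Proposition 3.2(b) and (D3), the abelianization of $G$ is finitely generated. Each $g\in G$ agrees with an element of $G^c$ on any given compact subset of $I^\circ$. So $G^c/[G^c,G^c]$ is central in $G/[G^c,G^c]$. The latter group is thus nilpotent with finitely generated abelianization, and so it is finitely generated. It remains to prove the following.

**Lemma 5.1.** *If $\Gamma$ is finitely generated, then some finitely generated subgroup $H\le G$ contains $[G^c,G^c]$.*

*Proof.* We first realize all germs, as one does for topological full groups (compare [Ta]). We then glue them.

*Germs.* We may assume $0\in I^\circ$. Let $S\ni1$ be a finite symmetric generating set of $P$, and put $c=\max S$. Let $T$ be a finite set of positive generators of the $\mathbb ZP$-module $A_0$. Put $t_0=\max T$ and $U=[0,2ct_0]$. After multiplying $T$ by a small element of $P$, the maps
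$$u\mapsto su,\qquad u\mapsto u+st\qquad(s\in S,\ t\in T)$$
agree near $U$ with elements of $G$. Put these elements into $H$. Call a germ *realized* if it is the germ of an element of $H$.

Let $A_1$ be the set of $b\in A_0$ with this property: whenever $u,v\in U$ and $v-u\in b+\mathbb Zt_0$, the translation germ from $u$ to $v$ is realized. Points of $U$ can be moved into $[0,t_0]$ by steps of length $t_0$. It follows that $A_1$ is a subgroup containing every $st$.

Let $b\in A_1\cap[0,t_0)$, $s\in S$ and $u\in[0,t_0]$. The path
$$u\mapsto s^{-1}u\mapsto s^{-1}u+b\mapsto u+sb$$
stays in $U$, so $sb\in A_1$. Since also $st_0\in A_1$, we get $sA_1\subset A_1$. Hence $A_1=A_0$.

By alternately translating into $[0,t_0]$ and scaling, we realize a germ of any given slope from any point of $U$ to some point of $U$. So all germs of $\Gamma_0$ between points of $U$ are realized.

Now add the following finitely many elements to $H$:

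- for one point $a\in A\cap U$ in each class of $Q$, and each $s\in S$, an element fixing $a$ with left slope $1$ and right slope $s$;
- a push of $I$, and an element carrying a fundamental interval of that push into $U$;
- a push of $[0,\beta]$;
- a non-trivial element of $G^c$.

The first two items ensure that every germ of $G$ at a point of $I^\circ$ is realized. In particular, the $H$-orbit of $0$ is dense. So $H$ contains a push of $[e,\beta]$ for a dense set of points $e$.

*Gluing.* Let $g\in G$, and let $u_1<u_2<u_3<u_4$ lie in $I^\circ$. Suppose $h_1,h_2\in H$ agree with $g$ on $[u_1,u_3]$ and $[u_2,u_4]$ respectively. Then $k=h_2^{-1}h_1$ is the identity on $[u_2,u_3]$.

Choose $v\in H$ supported in $[u_2,\beta]$ with $v(u_3)>u_4$. The element $vkv^{-1}$ agrees with $k$ on $[\alpha,u_2]$ and is the identity on $[u_2,u_4]$. So $h_2vkv^{-1}$ agrees with $g$ on $[u_1,u_4]$. By compactness, $g$ agrees with an element of $H$ on any compact subset of $I^\circ$.

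It follows that $H\cap G^c$ is a non-trivial normal subgroup of $G$. We finish with Higman's commutator trick. Some $f\in H\cap G^c$ moves an interval $K$ off itself. For $g,h\in G_K$ we then have $[g,h]=[[g,f],h]\in H\cap G^c$. Any two elements of $G^c$ can be conjugated simultaneously into $G_K$, so $[G^c,G^c]\le H$. ∎

### 5.3 Sufficiency for $n\ge2$

Conditions (1)–(4) for $n$ imply those for $n-1$. So by induction $G$ is of type $\mathrm{FP}_{n-1}$. By Proposition 3.2(b) and (D2), it suffices to prove that $d_{n+1}(\mathrm{Emb})=0$.

By (4) and Proposition 4.1(b), $d_k$ vanishes on free presheaves for $k\le n-1$. By dimension shifting, it vanishes on all presheaves in these degrees. So $d_n$ is right exact. By (2), $d_n$ vanishes on constant presheaves, so $d_{n+1}$ is right exact on those.

Let $\Xi$ be the set of homeomorphisms $\mathbb R\to I^\circ$ that are PL on every interval. The group $\Gamma$ acts on $\Xi$ by precomposition. Restriction gives an exact sequence of presheaves
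$$0\to W'\to\mathbb Z\Xi\to\mathrm{Emb}\to0.$$
Consider all triples $(\omega_1,\omega_2,K)$ in which $\omega_1,\omega_2\in\Xi$ agree on the half-line $K$. Form $X=\bigoplus X_K\subset N=\bigoplus\mathbb Z\Gamma$, with one summand for each triple. Define $\varphi:N\to\mathbb Z\Xi$ by $\gamma\mapsto(\omega_1-\omega_2)\gamma$. This map has two properties.

*First, $\varphi(X)=W'$.* Clearly $\varphi(X)\subset W'$. The group $W'([a,b])$ is spanned by differences $\omega_1-\omega_2$ of maps that agree on $[a,b]$. For such a pair there is an $\omega\in\Xi$ equal to $\omega_1$ on $(-\infty,b]$ and to $\omega_2$ on $[a,\infty)$. Both $\omega_1-\omega$ and $\omega-\omega_2$ lie in $\varphi(X([a,b]))$.

*Second, the class identifies $\operatorname{coker}\varphi$ with $\mathbb ZQ$.* Indeed, if $\omega_1$ and $\omega_2$ have the same class, then some $\omega\in\Xi$ agrees with $\omega_1$ near $-\infty$ and with $\omega_2$ near $+\infty$.

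By Proposition 4.1(a), $d_n(X)=d_n(N)=0$. The first property gives $d_n(W')=0$, so $d_{n+1}(\mathbb Z\Xi)\to d_{n+1}(\mathrm{Emb})$ is onto. The second property and (5.1) show that $d_{n+1}(N)\to d_{n+1}(\mathbb Z\Xi)$ is onto.

The composite $N\to\mathrm{Emb}$ therefore induces a surjection on $d_{n+1}$. But it factors through $N/X$, and $d_{n+1}(N/X)=0$. So $d_{n+1}(\mathrm{Emb})=0$, which proves Theorem A. ∎

## 6. Proof of Theorem B

### 6.1 Necessity

Let $G$ be finitely presented, with a fixed finite symmetric generating set. We extend its action to a space of approximate Dedekind cuts. The argument is in the spirit of Matui's use of subshifts of finite type [Ma].

Let $M$ range over the directed set of finitely generated semimodules in $A_{>0}$. Let $\mathrm{Cut}(M)$ be the set of subsets $\xi\subset A$ with $\xi-M\subset\xi$, $\alpha\in\xi$ and $\beta\notin\xi$.

Let $g\in G$ be given by $\gamma_i\in\Gamma$ on $[a_{i-1},a_i]$, where $\alpha=a_0<\dots<a_k=\beta$. Suppose all $a_i-a_{i-1}$ lie in $M$. For $\xi\in\mathrm{Cut}(M)$ there is a unique $i$ with $a_{i-1}\in\xi$ and $a_i\notin\xi$. Put
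$$c(g,\xi)=\gamma_i,\qquad g\cdot\xi=\gamma_i(\xi).$$
Since $M$ is $P$-invariant, $g\cdot\xi$ lies in $\mathrm{Cut}(M)$, and $a_j\in\xi$ if and only if $g(a_j)\in g\cdot\xi$.

These definitions are unchanged by refinements whose gaps lie in $M$. So for fixed $g,h$ and large $M$, we have $c(gh,\xi)=c(g,h\cdot\xi)\,c(h,\xi)$ for all $\xi$. As $G$ is finitely presented, for large $M$ the formulas for the generators define an action of $G$ on $\mathrm{Cut}(M)$ and a cocycle $c$. Any fixed $g$ acts by the formula above once $M$ is large enough.

Choose a finite set $E\subset A\cap I^\circ$ that contains the breakpoints of the generators and a representative of each $G$-orbit of pairs. Take $M$ large enough to contain all positive differences of points of $E\cup\{\alpha,\beta\}$. We may also arrange that
$$e\in\xi\iff g(e)\in g\cdot\xi\qquad\text{for all }\xi\text{ and all }g,e\text{ with }e,g(e)\in E.\tag{6.1}$$
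Indeed, point stabilizers are products of two groups $G_J$, so they are finitely generated. Hence (6.1) follows from its instances for finitely many pairs $(g,e)$.

For $\xi\in\mathrm{Cut}(M)$, define $\bar\xi\subset A$ as follows. It contains the points $\le\alpha$ and omits the points $\ge\beta$. It contains $a\in A\cap I^\circ$ if and only if $g(a)\in g\cdot\xi$, where $g$ is chosen with $g(a)\in E$.

By (6.1), this is well defined, $\bar\xi\cap E=\xi\cap E$, and $\overline{g\cdot\xi}=g(\bar\xi)$. Moving pairs into $E$ shows that $\bar\xi$ is an initial segment of $A$. On initial segments our action is the usual one, and $c$ is a one-sided germ at the cut point. Thus $g\cdot\xi$ and $g\cdot\bar\xi$ agree on $E$ for all $g$. Since $E$ contains the breakpoints of the generators, induction on word length gives $c(g,\xi)=c(g,\bar\xi)$ for all $g$.

Take $e<e'$ in $E$, and let $\xi=\{e\}\cup(e-M)$. The cut point $u$ of $\bar\xi$ lies in $[e,e']$. Let $a\in A$ be arbitrary. Choose $\gamma\in\Gamma_0$ with $\gamma(a)\in E$ and with slope so small that $\gamma(u)\in I^\circ$. Choose $g\in G$ equal to $\gamma$ near $u$.

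Then $g\cdot\xi=\gamma(\xi)$ and $g\cdot\bar\xi=\gamma(\bar\xi)$ agree at $\gamma(a)$. So $\xi$ and $\bar\xi$ agree at $a$. Hence $\xi=\bar\xi$ is an initial segment, which means that $M=A_{>0}$.

### 6.2 Sufficiency

Suppose $G$ is of type $\mathrm{FP}_2$ and $A_{>0}$ is generated by a finite set $T$. By Theorem A, $\Gamma$ is of type $\mathrm{FP}_2$. Metabelian groups of type $\mathrm{FP}_2$ are finitely presented [BS80], so $\Gamma$ is finitely presented.

Let $\widehat G$ be the group of PL homeomorphisms of $\mathbb R$. Let $\widehat G_0$ be the finite-index subgroup of elements of class $0$, and let $\widehat G^c$ be the subgroup of compactly supported elements. We show that $\widehat G_0$ is finitely presented, and then transfer this to $G$.

**Step 1: $\widehat G$, and hence $\widehat G_0$, is finitely presented.**

We use the generators of Brin and Squier [BrS]. Let $g(a,p)$ be the identity to the left of $a$ and have slope $p$ to the right of $a$. The subgroup $R$ of elements supported in $[0,\infty)$ is generated by the $g(a,p)$ with $a\ge0$.

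The group $R$ is finitely generated. Indeed, its group of germs at $+\infty$ is $\Gamma_0$, and the kernel of the germ map is the union of the conjugates of $G_{[0,a]}$ by powers of $g(0,p)$, for any $a>0$ and $p\ne1$.

Start with the finitely presented group generated by $\Gamma$ and a copy $g(0,P)$ of $P$ that commutes with $P\le\Gamma$. In it, define $g(a,p)=\gamma g(0,p)\gamma^{-1}$ for any $\gamma$ with $\gamma(0)=a$. Let $R_0$ be a finitely generated subgroup that contains $g(0,P)$ and maps onto $R$. Impose finitely many relations, true in $\widehat G$, to ensure that:

- $p\,g(0,p)^{-1}$ centralizes $R_0$ for all $p\in P$;
- translation by each $t\in T$ conjugates $R_0$ into itself.

Then $P$ normalizes $R_0$, so $R_a=\gamma R_0\gamma^{-1}$ depends only on $a=\gamma(0)$. Moreover $R_{a+pt}\le R_a$ for $p\in P$ and $t\in T$. Since $T$ generates $A_{>0}$, we get $R_b\le R_a$ whenever $a\le b$. Consequently
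$$g(a,p)\,g(b,q)\,g(a,p)^{-1}=g(a+p(b-a),q)\qquad(a\le b).$$
By moving the factors with the smallest $a$ to the left, we can write every element as $\gamma\,g(a_1,p_1)\cdots g(a_k,p_k)$ with $a_1<\dots<a_k$ and all $p_i\ne1$. Such a product is the identity map only if $\gamma=1$ and $k=0$. So we have a finite presentation of $\widehat G$.

**Step 2: approximations of $\widehat G^c$.**

Fix $t>0$ in $A_0$, and let $\tau$ be translation by $t$. Let $S$ be a finite generating set of $G_J$, where $J=[0,2t]$. For $s\in S$ put $s_k=\tau^ks\tau^{-k}$.

If $a<b<c<d$, then $G_{[a,c]}$ and $G_{[b,d]}$ generate $G_{[a,d]}$. Indeed, after multiplying by an element of one of them, any element of $G_{[a,d]}$ fixes a chosen point of $A\cap(b,c)$, and it then splits at that point. So for $j\geq i+2$, the group $G_{[it,jt]}$ is generated by the $s_k$ with $i\le k\le j-2$.

A *stage* is a group $\Theta$ with generators $s_k$ ($s\in S$, $k\in\mathbb Z$) and the following relations:

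- $[s_i,s'_j]=1$ for all $s,s'\in S$ and $|i-j|\ge2$;
- finitely many further relations that hold in $\widehat G^c$, together with all their images under powers of the shift $\sigma:s_k\mapsto s_{k+1}$.

The stages form a directed system with limit $\widehat G^c$.

Let $x$ be a push of $I$. Choose a PL homeomorphism from $[0,t]$ to a fundamental interval of $x$, and extend it to $\omega:\mathbb R\to I^\circ$ with $\omega\tau=x\omega$. Conjugation by $\omega$ gives a homomorphism $\Theta\to\widehat G^c\to G$.

*This homomorphism factors through a finitely presented group.* Choose $y\in\widehat G_0$ equal to the identity on $(-\infty,2t]$ and to $\tau$ on $[3t,\infty)$. Put $z=\tau^{-1}y$ and $y_1=\tau y\tau^{-1}$. Let $\Phi$ have generators $S,\tau,y$. Its relations are the finitely many further relations of $\Theta$, together with
$$[z,y_1]=[z,s_3]=[z,s_4]=[y,s_0]=[s_0,s'_2]=[s_0,s'_3]=1\qquad(s,s'\in S).$$
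These hold in $\widehat G_0$, and conjugation by $\omega$ defines a homomorphism $\Phi\to G$.

In $\Phi$, the relation $[z,s_k]=1$ says that $ys_ky^{-1}=s_{k+1}$. If it holds for $k-1$ and $k$, then $s_{k+1}=y_1s_ky_1^{-1}$ commutes with $z$. So it holds for all $k\ge3$. Conjugating by $y$ now gives $[s_0,s'_k]=1$ for all $k\ge2$. Hence $\Theta\to G$ factors through $\Phi$.

**Step 3: $\widehat G_0$ acts on some stage.**

Call an automorphism of $\Theta$ *locally inner* if it agrees with an inner automorphism on each finite set. Such automorphisms form a group. They preserve all normal subgroups, so they descend to later stages. Let $\mathcal L$ be the direct limit of these groups. Let $\pi:\mathcal L\to\operatorname{Aut}(\widehat G^c)$ be the natural map, with kernel $\mathcal K$. We regard $\widehat G_0$ as a subgroup of $\operatorname{Aut}(\widehat G^c)$ by conjugation, and we shall lift it to $\mathcal L$.

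Call an automorphism $\phi$ of $\Theta$ *bounded* if the set $\{\sigma^{-k}\phi^{\pm1}(s_k):s\in S,\ k\in\mathbb Z\}$ is finite. Bounded automorphisms form a group containing $\sigma$ and the inner automorphisms. We use the following principle.

(∗) Let $\phi$ be bounded. Any family of identities $\phi(s_k)=\sigma^k(w_{s,k})$ that holds in $\widehat G^c$, with the words $w_{s,k}$ taken from a finite set, holds at a later stage.

This is true because, up to shift, there are only finitely many such identities. In particular, $\pi$ is injective on the subgroup $\mathcal F\le\mathcal L$ represented by bounded automorphisms.

*(i) Eventual translations.* Let $\mathcal T\le\widehat G_0$ consist of the elements that are translations near each of $\pm\infty$. We claim that $\mathcal T\le\pi(\mathcal F)$.

Let $f\in\mathcal T$. Choose an even $m$ with $|f(u)-u|<mt/2$ for all $u$. Choose a locally PL homeomorphism $f_1$ that fixes all points $(i+\frac12)mt$ and agrees with $f$ at all points $imt$. Then $f_2=f_1^{-1}f$ fixes all points $imt$. The displacements $f(imt)-imt$ take finitely many values. So we may arrange that each of $f_1,f_2$ has only finitely many different restrictions to the blocks between these fixed points, up to conjugation by powers of $\tau$.

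Write each restriction as a word in the generators supported in its block, using finitely many words up to shift. For each of $f_1$ and $f_2$, words from different blocks commute in $\Theta$, and each $s_k$ commutes with all but the nearby words. So conjugation by the infinite product of the words is a bounded, locally inner automorphism. This proves the claim.

We identify $\mathcal T$ with its lift in $\mathcal F$. Then $\mathcal T\cap\mathcal K=1$. The subgroup $\widehat G^c\le\mathcal T$ consists of the inner automorphisms, so it is normal in $\mathcal L$. By (∗), $\tau$ is represented by $\sigma$ at all sufficiently late stages.

An element of $\mathcal K$ fixes the finitely many $s_0$ at a late stage. It follows that
$$\kappa\in\mathcal K\ \text{ and }\ [\kappa,\tau]=1\ \Longrightarrow\ \kappa=1.\tag{6.2}$$

*(ii) One-sided elements.* Let $g\in\widehat G_0$ be the identity near $-\infty$. Put $\nu=g\tau g^{-1}\in\mathcal T$. We construct a lift $\tilde g\in\mathcal L$ of $g$ with $\tilde g\tau\tilde g^{-1}=\nu$.

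The homeomorphism $\nu\tau^{-1}$ is the identity near $-\infty$. For some $m$ we have $\nu^{-m}(u)\le u-t$ for all $u$. By (∗), there are a stage and an integer $i_0$ such that, as automorphisms of that stage,
$$\nu\tau^{-1}(s_i)=s_i\quad(i\le i_0),\qquad \nu^{-m}(s_j)\in\langle s'_i:s'\in S,\ i<j\rangle\quad(j\in\mathbb Z).$$

Put $g_k=\nu^k\tau^{-k}$. Then $g_{k+1}=g_k\,\tau^k(\nu\tau^{-1})\tau^{-k}$, and the last factor fixes $s_i$ for $i\le i_0+k$. So as $k\to+\infty$, the $g_k$ stabilize on every finite set. Their limit $\tilde g$ is an injective endomorphism that is inner on each finite set, and $\tilde g\tau=\nu\tilde g$.

The image of $\tilde g$ contains $s_i$ for $i\le i_0$ and is invariant under $\nu^{\pm1}$. By induction on $j$, it contains every $s_j$. So $\tilde g$ is an automorphism. As homeomorphisms, the $g_k=g\tau^kg^{-1}\tau^{-k}$ eventually agree with $g$ on each compact set, so $\pi(\tilde g)=g$.

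Next, $\tilde g$ normalizes $\mathcal T$. Let $f\in\mathcal T$, and let $f_g\in\mathcal T$ be the homeomorphism $gfg^{-1}$. Then $\tilde g^{-1}f_g\tilde g=f\kappa$ with $\kappa\in\mathcal K$. The group $\mathcal T/\widehat G^c$ is abelian, so $f_g$ commutes with $\nu$ modulo $\widehat G^c$. Hence $f\kappa$ commutes with $\tau$ modulo $\widehat G^c$, and so does $f$. Therefore $[\kappa,\tau]\in\widehat G^c\cap\mathcal K=1$, and $\kappa=1$ by (6.2).

By symmetry, elements that are the identity near $+\infty$ also have lifts that normalize $\mathcal T$.

*(iii) The lift.* Let $\mathcal N$ be the normalizer of $\mathcal T$ in $\mathcal L$. If $\kappa\in\mathcal N\cap\mathcal K$, then $[\kappa,\tau]\in\mathcal T\cap\mathcal K=1$, so $\kappa=1$ by (6.2). Thus $\pi$ is injective on $\mathcal N$.

The elements treated in (ii) generate $\widehat G_0$, so $\widehat G_0\le\pi(\mathcal N)$. This gives a homomorphism $\widehat G_0\to\mathcal L$ that extends the inclusion of $\widehat G^c$. By Step 1, it comes from an action of $\widehat G_0$ on some stage $\Theta$. After passing to a later stage, each $s\in S$ acts as conjugation by $s_0$.

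**Step 4: conclusion.**

Write $G_J=F_S/N$ with $F_S$ free on $S$. By Step 3, the map $F_S\to\Theta$ given by $s\mapsto s_0$ sends $N$ into the centre. So it kills $[N,F_S]$. Since $G_J$ is of type $\mathrm{FP}_2$, the group $N/[N,F_S]$ is finitely generated. Hence $N$ is killed at a later stage.

By Step 2, the inclusion $G_{\omega J}\to G$ now factors through a finitely presented group $\Phi$. By Lemma 2.1, $G$ is obtained from $G_{\omega J}$ by adding finitely many generators and relations. Add the same generators and relations to $\Phi$. The result is a finitely presented group that has $G$ as a retract. So $G$ is finitely presented. ∎

## 7. Proof of Theorem C

We use the following published results.

- **(S1)** [MMV, Theorem 3.2] Let $H$ act on a contractible complex with finitely many orbits of cells in each dimension. Suppose that for each cell of dimension $k\le m$, the restriction of $\chi$ to its stabilizer is non-zero and lies in $\Sigma^{m-k}$. Then $[\chi]\in\Sigma^m(H)$. In particular, membership in $\Sigma^m$ passes from the base to an ascending HNN extension.
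- **(S2)** (A case of Meinert's inequality; see [BG].) If $H_1,H_2$ are of type $\mathrm F_m$ and $[\chi_i]\in\Sigma^{m-1}(H_i)$, then $[\chi_1+\chi_2]\in\Sigma^m(H_1\times H_2)$.
- **(S3)** [BGK, Theorem 2.1] Let $\langle H,x\rangle$ be an ascending HNN extension with $x^{-1}Hx\le H$ and $H$ of type $\mathrm F_m$. If $\chi(H)=0$ and $\chi(x)>0$, then $[\chi]\in\Sigma^m(\langle H,x\rangle)$.
- **(S4)** [K, Theorem A1] In a finitely presented group without non-abelian free subgroups, a non-zero sum of two characters outside $\Sigma^1$ lies outside $\Sigma^2$.

The group $G$ has no fixed point in $I^\circ$, and its two endpoint slopes are independent. So $[\chi_\alpha],[\chi_\beta]\notin\Sigma^1(G)$ by [BNS, Theorem 8.1]. The group $G$ has no non-abelian free subgroups [BrS]. By (S4), the arc in Theorem C lies outside $\Sigma^2(G)$. Now let $\chi\ne0$ be a character not on this arc.

*Case 1: $\chi(G^c)\ne0$.* We prove that $[\chi]\in\Sigma^m(G)$ by induction on $m\le n$, simultaneously for all intervals and all such characters. The case $m=0$ is trivial.

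Every element of $G^c$ is conjugate into $G_J^c$, for any $J\subset I$. So by induction $[\chi|G_J]\in\Sigma^{m-1}(G_J)$. The group $G$ acts on the full simplex with vertex set $A\cap I^\circ$, with finitely many orbits in each dimension. Each stabilizer is a product of at least two groups $G_J$. Now apply (S2) and (S1).

*Case 2: $\chi(G^c)=0$.* Here we follow the method of [BGK] and [SZ]. Write
$$\chi(g)=\psi_\alpha(g'(\alpha))+\psi_\beta(g'(\beta)),\qquad\psi_\alpha,\psi_\beta\in\operatorname{Hom}(P,\mathbb R).$$
By symmetry, we may assume that $\psi_\beta$ is not a non-negative multiple of $\log$. By Lemma 2.1 and (S1), we may replace $I$ by $[a,\beta]$ with $a>\alpha$. So we may assume $\psi_\alpha=0$.

The open cone $\{\log<0,\ \psi_\beta>0\}$ in $P\otimes\mathbb R$ is non-empty, so it contains a primitive $p\in P$. Use this $p$ in the proof of Lemma 2.1. Then (S3) applies to the first extension, and (S1) applies to the remaining ones. Hence $[\chi]\in\Sigma^n(G)$. ∎

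## 8. The corollaries

**Lemma 8.1.** *Let $\lambda>1$ be an algebraic integer, let $P=\langle\lambda\rangle$, and let $A$ be a finitely generated $\mathbb ZP$-module. Then $G$ is of type $\mathrm{FP}_\infty$.*

*Proof.* Let $f$ be the minimal polynomial of $\lambda$. The group $Q$ is finitely generated and is killed by $f(1)\ne0$, so it is finite.

Let $L$ be the $\mathbb Z[\lambda]$-span of a finite generating set of $A$; it is a finitely generated abelian group. Then $\Gamma$ is an ascending HNN extension of $L$, with stable letter $x:u\mapsto\lambda^{-1}u$. This gives (2) and (3) for all $n$.

The cosets $\gamma L$ with $\gamma'\le1$ span a subtree of the Bass–Serre tree, with edges $\{\gamma L,\gamma xL\}$. Its chain complex is an exact sequence
$$0\to\Lambda\otimes_{\mathbb ZL}\mathbb Z\to\Lambda\otimes_{\mathbb ZL}\mathbb Z\to\mathbb Z\to0.$$
Since $\Lambda$ is free over $\mathbb ZL$, this gives (4) for all $n$. ∎

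### Proof of Corollary D

(a) If $\lambda$ is transcendental, then $Q\cong\mathbb Z$, so $G(\lambda)$ is not finitely generated. Let $\lambda$ be algebraic, with primitive minimal polynomial $f\in\mathbb Z[t]$. Then $Q=\mathbb Z/f(1)$ is finite and $\Gamma_0\cong\Gamma$. The Wang sequence gives $H_2(\Gamma;\mathbb Z)=(\wedge^2A)_P$. This is a quotient of
$$(A\otimes A)_P=\mathbb Z[t^{\pm1}]/(f(t),f(t^{-1})).$$

Suppose $\lambda^{-1}$ is not a root of $f$. Then this ring has non-zero characteristic. It is finite modulo each prime, because $f$ is primitive. So it is finite, and $G(\lambda)$ is finitely generated.

Suppose $\lambda^{-1}$ is a root of $f$. Then $A$ has a ring involution with $\bar\lambda=\lambda^{-1}$. The map $a\wedge b\mapsto a\bar b-\bar ab$ is defined on $(\wedge^2A)_P$, and its image contains $(\lambda-\lambda^{-1})\mathbb Z[\lambda+\lambda^{-1}]$. If $G(\lambda)$ is finitely generated, this image is a finitely generated abelian group. Then $\lambda+\lambda^{-1}$ is integral, and hence so is $\lambda$. Lemma 8.1 gives the converse.

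(b) Suppose $G(\lambda)$ is of type $\mathrm{FP}_2$. By (4), the augmentation ideal of $\Lambda$ is generated as a left ideal by finitely many elements $\delta_i-1$ with $\delta_i'\le1$. So the graph on $\{\gamma:\gamma'\le1\}$ with edges $\{\gamma,\gamma\delta_i\}$ is connected.

Along such an edge, $\gamma(0)$ changes by $\gamma'\delta_i(0)$. Hence the $\delta_i(0)$ generate $A$ over $\mathbb Z[\lambda^{-1}]$. So $A\subset\lambda^k\mathbb Z[\lambda^{-1}]$ for some $k$. This gives $\lambda\in\mathbb Z[\lambda^{-1}]$, so $\lambda$ is integral. Lemma 8.1 gives the converse.

(c) By (b) and Theorem B, we may assume that $\lambda$ is an algebraic integer. We must decide when $A_{>0}$ is finitely generated.

Suppose $\lambda$ is Perron. Put $L=\mathbb Z[\lambda]$, and let $e:L\otimes\mathbb R\to\mathbb R$ extend the inclusion $L\subset\mathbb R$. Let $v$ be the $\lambda$-eigenvector of multiplication by $\lambda$ with $e(v)=1$. Choose a rational polyhedral cone $C$ with $v$ in its interior and $e>0$ on $C\setminus\{0\}$. By Gordan's lemma, the monoid $C\cap L$ is finitely generated. For $a\in A_{>0}$ and large $k$, the element $\lambda^ka$ lies in $L$, and its direction tends to that of $v$. So it eventually lies in $C\cap L$. Hence $A_{>0}$ is finitely generated.

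Suppose instead that $\lambda$ has a conjugate $\mu\ne\lambda$ with $|\mu|\ge\lambda$. Let $a\mapsto a^*$ be the embedding $A\to\mathbb C$ with $\lambda^*=\mu$. Assume that a finite set $T$ generates $A_{>0}$. Every $a\in A\cap(0,1]$ is then a sum $\sum\lambda^{k_i}t_i$ with $t_i\in T$, and the exponents $k_i$ are bounded above independently of $a$. So for a constant $c$,
$$|a^*|\le\sum|\mu|^{k_i}|t_i^*|\le c\sum\lambda^{k_i}t_i\le c.$$
But for $a=m\lambda-\lfloor m\lambda\rfloor$ we have $a^*-a=m(\mu-\lambda)$, which is unbounded. This is a contradiction. ∎

### Proof of Corollary E

Lemma 8.1 gives type $\mathrm{FP}_\infty$. Any finite subset of $A_{>0}$ stays positive when $\theta$ is replaced by a sufficiently close $\theta'\ne\theta$. So does the semimodule it generates, but $A_{>0}$ does not. By Theorem B, the group is not finitely presented. It has no non-abelian free subgroups by [BrS].

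The group contains Thompson's group $F=\langle x_0,x_1\rangle$ and a push $x$ of $[\theta,1]$. For dyadic $d\in(0,1)$, the subgroup of $F$ supported in $[0,d]$ commutes with $x$ if and only if $d<\theta$. So the group together with the triple $(x_0,x_1,x)$ determines $\theta$. A countable group has only countably many triples, so each isomorphism class occurs for at most countably many $\theta$. ∎

### Proof of Corollary F

Here $Q$ is finite. Since $A_0$ is locally cyclic and finitely generated over $\mathbb ZP$, every homology group of $\Gamma_0$ is finitely generated.

The complement of $\Sigma^1(\Gamma)$ consists of the $n+1$ characters given by the $q_i$-adic valuations on $P\cong\mathbb Z^n$ [BS80]. They sum to zero, and any $n$ of them are linearly independent. By Åberg's theorem [Å], $\Gamma$ is of type $\mathrm{FP}_m$ if and only if no positive combination of at most $m$ of these characters vanishes. So $\Gamma$ is of type $\mathrm{FP}_n$ but not $\mathrm{FP}_{n+1}$.

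By Meinert's theorem [Me], every character outside $\Sigma^{n-1}(\Gamma;\mathbb Z)$ is a positive combination of at most $n-1$ of these characters. Such a combination is not injective on $P$, whereas $\log$ is. So (4) holds, and Theorem A applies. ∎

## References

- [Å] H. Åberg, *Bieri–Strebel valuations (of finite rank)*, Proc. London Math. Soc. 52 (1986).
- [AG] *Action graphs, semiconjugacy, and non-embedding in Thompson's group V*, arXiv:2605.20564.
- [BB] M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
- [BE] R. Bieri, B. Eckmann, *Finiteness properties of duality groups*, Comment. Math. Helv. 49 (1974).
- [BG] R. Bieri, R. Geoghegan, *Sigma invariants of direct products of groups*, Groups Geom. Dyn. 4 (2010).
- [BGK] R. Bieri, R. Geoghegan, D. Kochloukova, *The Sigma invariants of Thompson's group F*, Groups Geom. Dyn. 4 (2010).
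- [BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).
- [BS80] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980).
- [BS] R. Bieri, R. Strebel, *On groups of PL-homeomorphisms of the real line*, Math. Surveys Monogr. 215, AMS, 2016.
- [BrS] M. Brin, C. Squier, *Groups of piecewise linear homeomorphisms of the real line*, Invent. Math. 79 (1985).
- [BrG] K. Brown, R. Geoghegan, *An infinite-dimensional torsion-free $\mathrm{FP}_\infty$ group*, Invent. Math. 77 (1984).
- [Cl] S. Cleary, *Groups of piecewise-linear homeomorphisms with irrational slopes*, Rocky Mountain J. Math. 25 (1995).
- [GS] É. Ghys, V. Sergiescu, *Sur un groupe remarquable de difféomorphismes du cercle*, Comment. Math. Helv. 62 (1987).
- [K] D. Kochloukova, *Subgroups of constructible nilpotent-by-abelian groups and a generalization of a result of Bieri, Neumann and Strebel*, J. Group Theory 5 (2002).
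- [Le] I. Leary, *Uncountably many groups of type FP*, Proc. London Math. Soc. 117 (2018).
- [Ma] H. Matui, *Some remarks on topological full groups of Cantor minimal systems*, Internat. J. Math. 17 (2006).
- [MMV] J. Meier, H. Meinert, L. VanWyk, *Higher generation subgroup sets and the Σ-invariants of graph groups*, Comment. Math. Helv. 73 (1998).
- [Me] H. Meinert, *The homological invariants for metabelian groups of finite Prüfer rank: a proof of the $\Sigma^m$-conjecture*, Proc. London Math. Soc. 72 (1996).
- [Mo] L. Molyneux, *Tree pairs for algebraic Bieri–Strebel groups*, arXiv:2602.08748.
- [MNS] L. Molyneux, B. Nucinkis, Y. Santos Rego, *The Sigma invariants for the golden mean Thompson group*, arXiv:2309.12213.
- [SZ] R. Spahn, M. Zaremsky, *The BNSR-invariants of the Stein group $F_{2,3}$*, J. Group Theory 24 (2021).
- [St] M. Stein, *Groups of piecewise linear homeomorphisms*, Trans. Amer. Math. Soc. 332 (1992).
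- [Ta] O. Tanner, *Studying Stein's groups as topological full groups*, arXiv:2312.07375.
- [Z] M. Zaremsky, *On the Σ-invariants of generalized Thompson groups and Houghton groups*, arXiv:1502.02620.
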